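\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\B}{\mathbb{B}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Large global solutions and the threshold of blow-up for the semilinear wave equation above the Strauss exponent}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\footnotesize
{\bf Abstract.}
We study $\pa_t^2u-\Delta u=|u|^p$ in $\R^3$ for $1+\sqrt2<p<3$, with compactly supported data of arbitrary size. Every global radial solution either decays like the small solutions of John, or is bounded above and below at the self-similar rate, with constants depending only on $p$. For $p$ close to $1+\sqrt2$, all radial solutions of the second kind converge to one and the same self-similar solution $U$. Without symmetry, for data $\ep(f,g)$ with $\int g>0$ and $p$ close enough to $1+\sqrt2$, we describe all $\ep>0$. There is a single threshold $\ep_*$, the threshold solution converges to a Lorentz transform of $U$, and the lifespan just above the threshold is comparable to $(\ep-\ep_*)^{-1/\mu}$, where $\mu$ depends only on $p$.
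\end{quote}

\tableofcontents

\section{Introduction}

This paper is concerned with the Cauchy problem
\begin{equation}\label{NW}
\begin{cases}
\pa_t^2u-\Delta u=|u|^p, &(x,t)\in\R^3\times(0,T),\\
u(x,0)=\ep f(x),\quad \pa_tu(x,0)=\ep g(x), &x\in\R^3,
\end{cases}
\end{equation}
where $f,g\in C_c^\infty(\R^3)$. The parameter $\ep>0$ is \emph{not} assumed to be small. We write $T_\ep$ for the lifespan of the solution $u=u_\ep$, and $I[g]=\int_{\R^3}g\,dx$.

John \cite{John} showed that the behaviour of small solutions changes at $p_S=1+\sqrt2$. Strauss \cite{Strauss} predicted the corresponding exponent in every dimension. His prediction was confirmed in a series of works ending with Georgiev--Lindblad--Sogge \cite{GLS}, Yordanov--Zhang \cite{YZ} and Zhou \cite{Zhou07}. By John \cite{John}, Lindblad \cite{Lindblad} and Zhou \cite{Zhou92}, for small $\ep$ one has
\[
T_\ep\approx
\begin{cases}
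C\ep^{-\frac{p(p-1)}{1+2p-p^2}}&\text{if }1<p<p_S,\\
\exp(C\ep^{-p(p-1)})&\text{if }p=p_S,\\
\infty&\text{if }p>p_S.
\end{cases}
\]
Ikeda--Sobajima--Wakasa \cite{ISW} derived the upper bounds, in all dimensions and also for weakly coupled systems, from one test function method. The only sign condition they need is $I[g]>0$.

The last line of the table is silent about larger data. Small solutions satisfy John's estimate
\begin{equation}\tag{D}\label{D}
T_\ep=\infty\quad\text{and}\quad |u(x,t)|\le C\langle t\rangle^{-1}\langle t-|x|\rangle^{2-p},
\end{equation}
whereas $T_\ep<\infty$ for large $\ep$ if $I[g]>0$. It is natural to ask which other global solutions exist, and what separates decay from blow-up.

For positive solutions of the heat equation between the Fujita and Sobolev exponents, the answer is due to Kavian \cite{Kavian} and Kawanago \cite{Kawanago}. Threshold solutions converge to the self-similar solution of Haraux--Weissler \cite{HW}. For the focusing wave equation, Duyckaerts--Kenig--Merle \cite{DKM} classified the global radial solutions when $p=5$. For $p=3$, numerical studies by Bizo\'n--Chmaj--Tabor \cite{BCT} and Bizo\'n--Zengino\u{g}lu \cite{BZ} point to a self-similar threshold. Donninger--Zengino\u{g}lu \cite{DZ} and Duyckaerts--Negro \cite{DN} constructed solutions with this behaviour, and it is conjectured in \cite{DN} that every global non-scattering solution is asymptotically self-similar. Self-similar solutions for other powers are studied by Kavian--Weissler \cite{KW} and Pecher \cite{Pecher}.

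To our knowledge, no classification of large global solutions was available for $p_S<p<3$. In this range the energy in forward self-similar variables increases, and it is infinite for the solution $U$ found below. The Lyapunov functional used by Merle--Zaag \cite{MZ} lives on backward cones. So the parabolic argument does not carry over.

Throughout the paper $p_S<p<3$ and
\[
k=\frac{3-p}{p-1},\qquad \eta=\frac{p^2-2p-1}{p-1}=p-2-k=1-pk\in(0,1).
\]
In the notation of \cite{ISW}, $\eta=-p\,\Gamma_S(3,p)$.

Our first purpose is to classify the global radial solutions. Each of them satisfies either \eqref{D} or
\begin{equation}\tag{S}\label{S}
c_p\le t\,(t-|x|)^{k}\,u(x,t)\le C_p\qquad\text{whenever $t-|x|$ is large enough},
\end{equation}
with positive constants depending only on $p$ (Theorem \ref{thm:A}). For $p$ near $p_S$, \eqref{S} implies convergence to a fixed self-similar solution $U$ (Theorem \ref{thm:B}).

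Our second purpose is to complete the table above without symmetry. If $I[g]>0$ and $p$ is close enough to $p_S$, then
\[
\begin{cases}
\eqref{D}\text{ holds}&\text{if }\ep<\ep_*,\\
u\text{ is global and converges to a Lorentz transform of }U&\text{if }\ep=\ep_*,\\
T_\ep<\infty,\ \text{ and }T_\ep\approx(\ep-\ep_*)^{-1/\mu}\text{ as }\ep\downarrow\ep_*&\text{if }\ep>\ep_*
\end{cases}
\]
(Theorem \ref{thm:C}).

The results have definite limits. We prove convergence only for $p$ near $p_S$; in the rest of the range we obtain only \eqref{S}. Without symmetry, the admissible interval of $p$ depends on $(f,g)$. The classification of all nonradial global solutions for a fixed $p$ remains open.

The paper is arranged as follows. Section \ref{sec:test} shows how a test function argument gives bounds valid for every global solution. Section \ref{sec:pre} collects pointwise estimates and a comparison lemma. Section \ref{sec:red} studies the limit $p\to p_S$, which is governed by a conformally invariant flow on $\Sp$. The main results open Sections \ref{sec:A}, \ref{sec:B} and \ref{sec:C}.

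\section{A test function estimate for global solutions}\label{sec:test}

By scaling and a translation in time, we assume in all proofs that the data are given at $t=2$ and are supported in $|x|\le1$. We set
\[
r=|x|,\qquad s=t-r,\qquad \xi=t+r,\qquad \Omega=t^{-1}s^{-k}.
\]
The solution is of class $C^2$ and vanishes for $s\le1$. It can be continued as long as it stays bounded, and it depends continuously on $\ep$. It satisfies
\[
u=\ep u_L+G|u|^p,
\]
where $G$ is the retarded solution operator. This operator is positive, and $GF$ at a point only involves points with smaller $t$ and $s$.

The free wave $u_L$ is supported in $1\le s\le3$ and satisfies $|u_L|\le C/t$. Along outgoing rays, $tu_L$ converges to a smooth function $\cF(s,\omega)$. A bar denotes the mean over $\omega\in\Sp$. We have $r\overline{u_L}=\overline\cF(s)$ for $\xi\ge3$, and $4\pi\int\overline\cF\,ds=I[g]$.

Put $w(s,\xi)=r\overline u$ and $Y=\pa_\xi w$. Since $4\pa_s\pa_\xi w=r\overline{|u|^p}$, for $\xi\ge3$ we have
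\begin{equation}\label{eq:Y}
Y(s,\xi)=\frac14\int_1^s r'\,\overline{|u|^p}\,ds'\ \ge\ \frac14\int_1^s (r')^{1-p}|w(s',\xi)|^p\,ds',\qquad r'=\frac{\xi-s'}2,
\end{equation}
with equality for radial $u$. Thus $Y$ is nonnegative and nondecreasing in $s$. For $s\ge3$ we have $w(s,\xi)=\int_s^\xi Y(s,\xi')\,d\xi'\ge0$.

\begin{proposition}\label{prop:test}
The following estimates hold with constants that depend only on $p$ and are uniform for $p\le5/2$.
\begin{itemize}
\item[\bf(i)] If $s\ge3$, $L>0$ and $s+2L<T_\ep$, then $w(s,s+2L)-w(s,s+L)\le CL^{-k}$.
\item[\bf(ii)] If $T_\ep=\infty$, then $\cR(s)=\lim_{\xi\to\infty}w(s,\xi)$ is finite, and $0\le\cR-w\le Cr^{-k}$ for $s\ge3$.
\item[\bf(iii)] If $T_\ep=\infty$, then $\int_I\cR^p\,ds\le C|I|^\eta$ for every interval $I\subset[3,\infty)$.
\item[\bf(iv)] If $T_\ep=\infty$ and $p\le5/2$, then $S^{-\eta}\int_1^S\cR_+^p\,ds\le M_0\,\eta^{1/(p-1)}$ for all $S\ge1$.
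\end{itemize}
\end{proposition}

\begin{proof}
{\bf(i)} Let $d$ be the difference to be estimated. On the square $[s,s+L]\times[s+2L,s+3L]$, \eqref{eq:Y} gives
\[
w(s',\xi)\ge z(s',\xi):=d+cL^{1-p}\int_{s+2L}^\xi\int_s^{s'}w^p.
\]
Rescale to the unit square, with coordinates $(x_1,x_2)$. Then $\pa_1\pa_2z\ge\lambda z^p$ with $\lambda=cL^{3-p}$, and $z=d$ on $\{x_1x_2=0\}$. Take the test function $\psi=((1-x_1)(1-x_2))^{p'}$, for which $\pa_1\pa_2\psi=(p')^2\psi^{1/p}$. Integration by parts and Young's inequality give
\[
d+\lambda\iint z^p\psi\le (p')^2\iint z\psi^{1/p}\le\lambda\iint z^p\psi+C\lambda^{-1/(p-1)}.
\]
This is {\bf(i)}.

{\bf(ii)} Sum {\bf(i)} over $L=2^j(\xi-s)$, $j\ge0$. For $s<3$ use $Y(s,\xi)\le Y(3,\xi)$.

{\bf(iii)} Let $I=[s-L,s]$. By {\bf(i)} and \eqref{eq:Y},
\[
CL^{-k}\ge\int_{s+L}^{s+2L}Y(s,\xi)\,d\xi\ge cL^{2-p}\int_Iw(s',s+L)^p\,ds'.
\]
By {\bf(ii)}, $\cR(s')\le w(s',s+L)+CL^{-k}$ on $I$. Since $p-2-k=1-pk=\eta$, the claim follows.

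{\bf(iv)} Let $L=e^{1/\eta}\ge e^6$, and put
\[
q(s)=w(s,Ls)_+,\qquad b_j=e^{-j}\int_1^{L^j}q^p\,ds.
\]
For $L^{j+1}\le s\le L^{j+2}$, \eqref{eq:Y} and the monotonicity of $w$ in $\xi$ give
\[
q(s)\ge\int_s^{2s}Y\,d\xi\ge cs^{2-p}\int_1^{s/L}q^p\,ds'\ge cs^{-k}b_j.
\]
Hence $b_{j+2}\ge c\eta^{-1}b_j^p$. The sequence $(b_j)$ is bounded by {\bf(iii)}, which forces $b_j\le(\eta/c)^{1/(p-1)}$ for all $j$. Finally, $\cR_+(s)\le q(s)+C(Ls)^{-k}$ for all $s\ge1$, and the last term contributes at most $C\eta^{-1}e^{-pk/\eta}\le C\eta^{1/(p-1)}$.
\end{proof}

\begin{remark}\label{rem:large}
We have $w\ge\ep\overline\cF$ for $\xi\ge3$. So {\bf(i)} with $s=3$, $L=1$ gives $\ep^p\int\overline\cF_+^{\,p}\,ds\le C$ whenever $T_\ep=\infty$. In particular, if $I[g]>0$, then $T_\ep<\infty$ for all large $\ep$.
\end{remark}

\section{Preliminaries}\label{sec:pre}

\subsection{John's estimates}

The first two lemmas are variants of estimates in \cite{John}.

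\begin{lemma}\label{lem:John}
For $h\ge0$ supported in $s\ge0$,
\[
c\,t^{-1}s^{2-p}\int_0^{s/2}h\ \le\ G\big(t^{-p}h(s)\big)\ \le\ C\,t^{-1}s^{2-p}\int_0^sh.
\]
\end{lemma}

\begin{proof}
For radial $F$ supported in $s\ge0$,
\begin{equation}\label{eq:radG}
rGF=\frac14\int_s^\xi\int_0^sr'F\,ds'\,d\xi'.
\end{equation}
We have $r'(t')^{-p}\le C(\xi')^{1-p}$, and the reverse inequality holds for $s'\le s/2$. It remains to note that $\int_s^\xi(\xi')^{1-p}d\xi'\approx rt^{-1}s^{2-p}$.
\end{proof}

Set
\[
m(s)=\sup\{t|u(x,t)|\;;\;t-|x|=s,\ 2\le t<T_\ep\}.
\]

\begin{lemma}\label{lem:decay}
\begin{itemize}
\item[\bf(i)] There is $c_0>0$, uniform for $p\le5/2$, with the following property. If for some $S\ge3$ the function $m$ is bounded on $[1,S]$ and $S^{-\eta}\int_1^Sm^p\le c_0\eta^{1/(p-1)}$, then \eqref{D} holds.
\item[\bf(ii)] The set of $\ep\ge0$ for which \eqref{D} holds is open in $[0,\infty)$.
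\end{itemize}
\end{lemma}

\begin{proof}
{\bf(i)} Restrict the supremum defining $m$ to $t\le T$, where $T<T_\ep$, and let $B(s)=\int_1^sm^p$. For $s\ge3$, Lemma \ref{lem:John} gives $m\le Cs^{2-p}B$. Therefore $B'\le Cs^{-1-(p-1)\eta}B^p$, and
\[
B(s)^{1-p}\ge B(S)^{1-p}-C\eta^{-1}S^{-(p-1)\eta}.
\]
For small $c_0$ this bounds $B$ independently of $s$ and $T$.

{\bf(ii)} Suppose $u_\ep$ satisfies \eqref{D}. Then it satisfies the hypothesis of {\bf(i)} strictly for large $S$. Let $\tilde m$ be the analogue of $m$ for $u_{\ep'}-u_\ep$. Lemma \ref{lem:John} gives
\begin{equation}\label{eq:gron}
\tilde m(s)\le C|\ep'-\ep|+C\int_1^s(m+\tilde m)^{p-1}\tilde m\,ds'.
\end{equation}
By Gronwall's inequality, $\tilde m\le C_S|\ep'-\ep|$ on $[1,S]$ for $\ep'$ near $\ep$. So $u_{\ep'}$ also satisfies the hypothesis of {\bf(i)}.
\end{proof}

\subsection{Comparison of two solutions}

Comparison arguments based on $G\ge0$ go back to \cite{John}; see also Beceanu--Soffer \cite{BS}. In the next lemma, each of $u_1,u_2$ is either a solution of \eqref{NW} or a \emph{self-similar solution}. By the latter we mean a homogeneous function supported in $s\ge0$ with $u=Gu^p$ and $u\approx\Omega$ there. Fix $S\ge3$, and assume that $t|u_1|$ is bounded for $1\le s\le S$. Put
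\[
h_i=G(1_{s\le S}|u_i|^p).
\]

\begin{lemma}\label{lem:order}
Suppose that $u_2$ is global and that $h_2\ge\Lambda h_1$ on $\{s\ge S\}$ for some $\Lambda>1$. Then $u_1$ is global, and $0\le\Lambda u_1\le u_2$ on $\{s\ge S\}$. Moreover:
\begin{itemize}
\item[\bf(i)] If $u_2\le C\Omega$ on $\{s\ge S\}$, then $u_1$ satisfies \eqref{D}.
\item[\bf(ii)] $u_1$ is not a self-similar solution.
\end{itemize}
\end{lemma}

\begin{proof}
On $\{s\ge S\}$ we have $u_i=h_i+G(1_{s>S}u_i^p)\ge0$. Since $\Lambda u_1^p\le(\Lambda u_1)^p$, the function $z=(\Lambda u_1-u_2)_+$ satisfies $z\le CG(1_{s>S}z)$ on compact time intervals. Hence $z=0$, which proves the first assertion.

Suppose now that $u_1\le C\Omega$. We claim that for every $j\ge0$,
\begin{equation}\label{eq:amp}
u_2\ge\Lambda^{p^j}u_1-o(\Omega)\qquad\text{as }s\to\infty.
\end{equation}
Indeed, if this holds for $j$, then $u_2^p\ge\Lambda^{p^{j+1}}u_1^p-o(\Omega^p)$. Apply $G$. By Lemma \ref{lem:John}, $G(o(\Omega^p))=o(\Omega)$ and $h_1=O(t^{-1}s^{2-p})=o(\Omega)$. This gives \eqref{eq:amp} for $j+1$.

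In case {\bf(i)}, \eqref{eq:amp} gives $u_1=o(\Omega)$. So $u_1$ is not self-similar, and Lemma \ref{lem:decay} applies. If $u_1$ were self-similar, \eqref{eq:amp} would give $u_2/\Omega\to\infty$ uniformly. This is impossible for a self-similar $u_2$, and it contradicts Proposition \ref{prop:test} {\bf(iii)} for a solution of \eqref{NW}.
\end{proof}

\section{The case of radial data with $p_S<p<3$}\label{sec:A}

\begin{theorem}\label{thm:A}
Let $1+\sqrt2<p<3$, and let $f,g\in C_c^\infty(\R^3)$ be radial.
\begin{itemize}
\item[\bf(i)] If $T_\ep=\infty$, then exactly one of \eqref{D} and \eqref{S} holds. The constants $c_p,C_p>0$ in \eqref{S} depend only on $p$.
\item[\bf(ii)] The set of $\ep\ge0$ with $T_\ep=\infty$ is closed. If $I[g]>0$, there is a smallest $\ep_*>0$ for which \eqref{D} fails, and $u_{\ep_*}$ is global and satisfies \eqref{S}.
\item[\bf(iii)] If $f=0$ and $0\le g\not\equiv0$, then $T_\ep<\infty$ for every $\ep>\ep_*$.
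\end{itemize}
\end{theorem}

\begin{remark}
In both cases of {\bf(i)}, $|u|\le C\Omega$, and hence $|u|^p\in L^1_tL^2_x$. So every global radial solution scatters in the energy space. In case \eqref{S}, however, the scale-invariant norm $\|u(t)\|_{L^{3(p-1)/2}}$ does not tend to zero.
\end{remark}

\begin{proof}
Let $u$ be global. By Proposition \ref{prop:test} {\bf(ii)} and the monotonicity of $Y$, the function $w$ is bounded on each strip $1\le s\le S$. Hence $m$ is locally bounded. Constants in Steps 1--3 depend only on $p$, while the meaning of ``large'' may depend on $u$.

\medskip\noindent
{\bf Step 1 (energy on outgoing cones).} Put $\Pi=\frac{1}{2(p+1)}r^{1-p}|w|^pw$. The equation gives
\begin{equation}\label{eq:cons}
\pa_s(w_\xi^2-\Pi)+\pa_\xi(w_s^2-\Pi)=0.
\end{equation}
On each strip, $w_{s\xi}=O(\xi^{1-p})$. So $\cR\in C^1$, and $w_s\to\cR'$ locally uniformly as $\xi\to\infty$. On the axis, $w_s=-w_\xi$ and $\Pi=0$. Therefore, for $s\ge3$,
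\[
E(s):=\int_s^\infty(Y^2-\Pi)\,d\xi\quad\text{satisfies}\quad E'(s)=-\cR'(s)^2.
\]
Let $\|Y\|_2$ be the $L^2$ norm in $\xi$ at fixed $s$. Since $0\le w\le\min\{\sqrt{2r}\,\|Y\|_2,\cR\}$,
\begin{equation}\label{eq:pot}
\int_s^\infty\Pi\,d\xi\le C\|Y\|_2^{2p-4}\cR^{5-p}\le\frac12\|Y\|_2^2+C\cR^{(1+2k)/k}.
\end{equation}

By Proposition \ref{prop:test} {\bf(iii)}, every interval of length $L$ in $[3,\infty)$ contains a point where $\cR\le CL^{-k}$. Thus $\liminf_{s\to\infty}\cR=0$. As $E$ is nonincreasing, \eqref{eq:pot} shows that $E\ge0$. Consequently $\int_s^\infty(\cR')^2\le E(s)$, and
\[
\cR(s)\le CL^{-k}+(LE(s))^{1/2}\qquad\text{for every }L>0.
\]
Optimizing in $L$ and using \eqref{eq:pot} again, we obtain
\begin{equation}\label{eq:wE}
\cR\le CE^{k/(1+2k)},\qquad \|Y\|_2^2\le CE,\qquad
w\le C\min\{E^{k/(1+2k)},(rE)^{1/2}\}.
\end{equation}

\medskip\noindent
{\bf Step 2 (upper bound).} Let $\phi(t)=u(0,t)=2Y(t,t)$. For large $s$, \eqref{eq:Y} and Proposition \ref{prop:test} {\bf(iii)} give
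\begin{equation}\label{eq:Ysup}
Y(s,\xi)\le
\begin{cases}
C\xi^{1-p}s^\eta\le Cs^{-1-k}&\text{if }\xi\ge2s,\\
\frac12\phi(\xi)&\text{if }s\le\xi\le2s.
\end{cases}
\end{equation}
For large $t$, put
\[
M(t)=\sup_{t/8\le t'\le t/2}(t')^{1+k}\phi(t'),
\]
and choose $s_1\in[t/8,t/4]$ with $\cR(s_1)\le Ct^{-k}$. Since $\int_{s_1}^\infty Y\,d\xi=\cR(s_1)$,
\begin{equation}\label{eq:E1}
E(s_1)\le\cR(s_1)\sup_\xi Y(s_1,\xi)\le C(1+M(t))\,t^{-1-2k}.
\end{equation}
Now use \eqref{eq:wE} and $E(s')\le E(s_1)$ along the incoming ray $\xi=t$. Since $2<p<4$,
\[
\phi(t)=2Y(s_1,t)+\frac12\int_{s_1}^t(r')^{1-p}w^p\,ds'\le Ct^{-1-k}+CE(s_1)^{\frac{1+k}{1+2k}}.
\]
Hence
\[
t^{1+k}\phi(t)\le C(1+M(t))^{\frac{1+k}{1+2k}}.
\]
The exponent is less than one. So $t^{1+k}\phi$ is bounded, and its upper limit is at most a constant depending only on $p$.

By \eqref{eq:wE}--\eqref{eq:E1}, we get $\cR\le Cs^{-k}$ and $Y\le Cs^{-1-k}$ for large $s$. Therefore
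\begin{equation}\label{eq:upper}
n(s):=s^km(s)\le C\qquad\text{for large }s.
\end{equation}
This constant is uniform for $p\le5/2$.

\medskip\noindent
{\bf Step 3 (lower bound).} Let $b(s)=s^{-\eta}\int_3^s\cR^p$ and $0<\delta\le1/2$. Split the integral \eqref{eq:Y} at $s'=(1-\delta)s$. In the first part, $r'\ge\delta\xi/2$, and $w\le\cR$ for $s'\ge3$. In the second part, use $|u|\le m/t$. Integrating in $\xi$ gives
\begin{equation}\label{eq:nb}
n(s)\le C\delta^{1-p}\big(b(s)+o(1)\big)+C\delta\sup_{[s/2,s]}n^p\qquad(s\to\infty).
\end{equation}

Suppose that \eqref{D} fails. By Lemma \ref{lem:decay}, for all $S\ge3$,
\[
\int_{1/S}^1\sigma^{\eta-1}n(\sigma S)^p\,d\sigma=S^{-\eta}\int_1^Sm^p\ge c_0\eta^{1/(p-1)}.
\]
In view of \eqref{eq:upper}, there are $\sigma_0,c>0$ such that, for every large $S$, we have $n(s)\ge c$ at some $s\in[\sigma_0S,S]$. Taking $\delta$ small in \eqref{eq:nb} gives $b(s)\ge c$. Hence $b(S)\ge c\sigma_0^\eta$ for all large $S$.

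For $\sigma\le1/2$ and $\xi\ge s$, Proposition \ref{prop:test} {\bf(ii)} now yields
\[
\|w(\cdot,\xi)\|_{L^p(3,\sigma s)}\ge(\sigma s)^{\eta/p}(c-C\sigma^k)\qquad\text{for large }s.
\]
Fix $\sigma$ small. Then $Y\ge c\xi^{1-p}s^\eta$ by \eqref{eq:Y}, and integration in $\xi$ gives $u\ge c\Omega$. This proves \eqref{S}. The two alternatives exclude each other because $p-2>k$.

\medskip\noindent
{\bf Step 4 (proof of (ii) and (iii)).} Integrate \eqref{eq:cons} over $\{t\ge2,\ s\le S\}$ and use $E(S)\ge0$. It follows that $\int_1^\infty(\cR')^2$ is at most a constant multiple of the initial energy. Hence $|\cR|\le C\sqrt s$, uniformly for global solutions with bounded $\ep$.

By \eqref{eq:radG}, $rG|u|^p$ is nonnegative and nondecreasing in $\xi$. Therefore $|w|\le C\sqrt s$, and $|u|^p\le C_Tr^{1-p}|u|$ for $t\le T$. The mean of $r^{1-p}$ over any sphere of radius $\rho$ is at most $C\rho^{1-p}$. Kirchhoff's formula thus gives
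\[
\|u(t)\|_\infty\le C+C_T\int_2^t(t-t')^{2-p}\|u(t')\|_\infty\,dt'.
\]
Since $p<3$, these solutions are uniformly bounded on $[2,T]$. This proves closedness. The rest of {\bf(ii)} follows from Lemma \ref{lem:decay} {\bf(ii)}, Remark \ref{rem:large} and {\bf(i)}.

In {\bf(iii)} we have $u_L\ge0$. Suppose that $u_\ep$ is global for some $\ep>\ep_*$. The first argument in the proof of Lemma \ref{lem:order} gives $0\le(\ep/\ep_*)u_{\ep_*}\le u_\ep$ everywhere. By \eqref{eq:upper} and Lemma \ref{lem:order} {\bf(i)}, $u_{\ep_*}$ satisfies \eqref{D}, a contradiction.
\end{proof}

We record a consequence for $p\le5/2$. Use \eqref{eq:upper} to absorb the last term of \eqref{eq:nb}, with a fixed small $\delta$. Proposition \ref{prop:test} {\bf(iv)} then shows that every global radial solution satisfies
\begin{equation}\label{eq:M1}
\limsup_{s\to\infty}s^km(s)\le M_1\eta^{1/(p-1)},
\end{equation}
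where $M_1$ is an absolute constant.

\section{Preliminaries for $p$ close to $p_S$}\label{sec:red}

From now on $p_S<p\le5/2$.

\subsection{A slow time}

Let $\B$ be the unit ball of $\R^3$. We write
\[
u=\eta^{1/(p-1)}\,\Omega\,a(\theta,y),\qquad \theta=\eta\log s,\qquad y=x/t\in\B.
\]
The sphere $|y|=1$ represents null infinity. Let $\beta=1/20$, and let $X$ be the Banach algebra of $\varphi\in C(\overline\B)$ with
\[
\|\varphi\|_X=\sup|\varphi|+\sup_{\omega\in\Sp}\,[\varrho\mapsto\varphi(\varrho\omega)]_{C^\beta[0,1]}<\infty.
\]

Parametrize the backward cone of $(x,t)$ by $s'$ and $\omega'\in\Sp$. For $F$ supported in $s\ge0$, Kirchhoff's formula becomes
\[
GF=\frac1{4\pi}\int_0^s\!\int_{\Sp}\frac{(r')^2F(r'\omega',s'+r')}{t-s'-x\cdot\omega'}\,d\omega'ds',\qquad
r'=\frac{(s-s')(\xi-s')}{2(t-s'-x\cdot\omega')}.
\]
Put $\sigma=s'/s$ and $\varrho=|y|$, and define
\[
D=1-\sigma(1-\varrho)-y\cdot\omega',\qquad J=1+\varrho-\sigma(1-\varrho),\qquad Q=2\sigma D+(1-\sigma)J.
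\]
Then $z:=s/t'=2D/Q$ and $r'/t'=1-\sigma z=(1-\sigma)J/Q$. We obtain
\begin{equation}\label{eq:GK}
\Omega^{-1}G(\Omega^p\varphi)(\theta)=\int_0^1\sigma^{\eta-1}K_\sigma\,\varphi(\theta+\eta\log\sigma)\,d\sigma,
\end{equation}
where
\[
K_\sigma\varphi(y)=\int_{\Sp}\mathcal K_\sigma\,\varphi\big((1-\sigma z)\omega'\big)\,d\omega',\qquad
\mathcal K_\sigma=\frac{(1-\sigma z)^2z^{p-2}}{4\pi D}.
\]
Let $P$ be the operator $K_0$ at $p=p_S$, that is,
\[
P\varphi(y)=\frac1{4\pi}\Big(\frac2{1+|y|}\Big)^{p_S-2}\int_{\Sp}(1-y\cdot\omega')^{p_S-3}\varphi(\omega')\,d\omega'.
\]
It depends only on the values of $\varphi$ on $\Sp$.

\begin{lemma}\label{lem:K}
The operator $P:C(\Sp)\to X$ is bounded, and
\[
\|K_\sigma-P\|_{X\to X}\le o(1)+C\sigma^\beta(1-\sigma)^{-1/2},
\]
where $o(1)\to0$ as $\eta\to0$, uniformly in $\sigma$.
\end{lemma}

\begin{proof}
With $D_0=1-y\cdot\omega'$, we have
\[
(1-\sigma)D_0\le D\le\min\{D_0,J,Q\},\qquad Q\ge(1-\sigma)^2.
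\]
In particular $z\le2$. Comparison with \eqref{eq:radG} gives
\[
\int\mathcal K_\sigma\,d\omega'=\frac{ts^{p-2}}{4r}\int_s^\xi r'(t')^{-p}\,d\xi'\le C.
\]
Fix the direction of $y$. For fixed $\sigma$, the kernel $\mathcal K_\sigma$ is a constant multiple of $J^2D^{p-3}Q^{-p}$, and $D,J,Q$ are uniformly Lipschitz in $\varrho$. Hence
\[
|\pa_\varrho\mathcal K_\sigma|\le C\mathcal K_\sigma/D\le C(1-\sigma)^{-p}D_0^{p-4},\qquad
|\pa_\varrho z|\le C(1-\sigma)^{-2}.
\]
Since $\int D_0^{p-4}d\omega'\le C(1-\varrho)^{p-3}$, it follows that
\begin{equation}\label{eq:Khol}
\|\mathcal K_\sigma(\varrho_1)-\mathcal K_\sigma(\varrho_2)\|_{L^1(\Sp)}\le C\min\{1,(1-\sigma)^{-5/2}|\varrho_1-\varrho_2|^{2/5}\}.
\end{equation}
The right-hand side is at most $C(1-\sigma)^{-1/2}|\varrho_1-\varrho_2|^\beta$. Together with the bound for $\pa_\varrho z$, this gives $\|K_\sigma\|\le C(1-\sigma)^{-1/2}$ and the boundedness of $P$.

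Let $\sigma\le1/2$. The function $\varphi((1-\sigma z)\omega')-\varphi(\omega')$ has $C^\beta$ norm in $\varrho$ at most $C\sigma^\beta\|\varphi\|_X$. Moreover $\mathcal K_\sigma/\mathcal K_0=1+O(\sigma)$. Interpolation with \eqref{eq:Khol} gives $\|K_\sigma-K_0\|\le C\sigma^\beta$. The same interpolation shows that $K_0\to P$ in norm as $p\to p_S$.
\end{proof}

Put $K(\tau)=K_{\exp(-\tau/\eta)}$. Lemma \ref{lem:K} gives
\begin{equation}\label{eq:eeta}
e(\eta):=\sup_{\tau\ge0}\int_0^\infty e^{-\tau'}\|K(\tau+\tau')-P\|\,d\tau'\to0\qquad(\eta\to0).
\end{equation}
By \eqref{eq:GK}, for $s\ge6$ the equation reads
\begin{equation}\label{eq:a}
a(\theta)=\int_0^\infty e^{-\tau}K(\tau)\,|a(\theta-\tau)|^p\,d\tau.
\end{equation}
Since $z\le2$, only points with $t'\ge3$ enter this formula. We may therefore define $a$ from $\chi(t)u$, where $\chi$ is a smooth cut-off that vanishes for $t\le2$ and equals $1$ for $t\ge3$.

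\begin{lemma}\label{lem:strip}
Fix $S$, and suppose that $T_\ep=\infty$ and $m$ is bounded on $[1,S]$. Then $\chi tu$ is a continuous function of $(s,y)\in[1,S]\times\overline\B$ and is bounded in $X$. Moreover, as $\ep\to0$,
\[
\ep^{-1}\chi tu\to\chi tu_L\ \text{ in }X,\qquad t(\pa_\ep u-u_L)\to0\ \text{ in }L^\infty,
\]
uniformly in $s\le S$ and in $p$.
\end{lemma}

\begin{proof}
Commute the equation with at most two rotation fields. Lemma \ref{lem:John} and Gronwall's inequality in $s$ show that these derivatives of $u$ are $O(1/t)$ on the strip. Hence, for $r\ge1$,
\[
4\pa_s\pa_\xi(ru)=r^{-1}\Delta_{\Sp}u+r|u|^p=O(r^{1-p}).
\]
So $\pa_\xi(ru)=O(t^{1-p})$ for large $t$. Since $1-|y|=s/t$, the function $\chi tu$ is H\"older continuous of order $p-2\ge2/5$ along radii.

For small $\ep$ all these bounds are $O(\ep)$. By Lemma \ref{lem:John} and Gronwall's inequality, $t|u-\ep u_L|\le C\ep^p$ and $t|\pa_\ep u-u_L|\le C\ep^{p-1}$. Interpolation gives the convergence in $X$.
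\end{proof}

Let $\cH$ be the space of jointly continuous functions $h(\tau,y)$ on $[0,\infty)\times\overline\B$ with $\|h\|=\sup_\tau\|h(\tau)\|_X<\infty$. We regard $X$ as the subspace of functions independent of $\tau$. For $S\ge6$ and $\theta_1=\eta\log S$, we call
\[
h(\tau)=\int_0^\infty e^{-\tau'}K(\tau+\tau')\,|a(\theta_1-\tau')|^p\,d\tau'
\]
the \emph{state} of $u$ at $\theta_1$. At $\theta=\theta_1+\tau$ we have
\[
G(1_{s\le S}|u|^p)=\eta^{1/(p-1)}\Omega\,e^{-\tau}h(\tau).
\]
So Lemma \ref{lem:order} applies to two solutions whose states satisfy $h_2\ge\Lambda h_1$.

The state determines the future through the Volterra equation
\begin{equation}\label{eq:Volt}
a(\theta_1+\tau)=e^{-\tau}h(\tau)+\int_0^\tau e^{-\tau'}K(\tau')|a(\theta_1+\tau-\tau')|^p\,d\tau'.
\end{equation}
The state at $\theta_1+T$ is
\[
(\Phi_Th)(\tau)=e^{-T}h(T+\tau)+\int_0^Te^{-\tau'}K(\tau+\tau')|a(\theta_1+T-\tau')|^p\,d\tau'.
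\]
Let $\Phi^0_T$ be defined in the same way with $K\equiv P$ and $p=p_S$.

Since $p>2$, the map $\varphi\mapsto|\varphi|^p$ is $C^1$ on $X$. Its derivative is uniformly continuous in $(\varphi,p)$ on bounded sets. By \eqref{eq:eeta}, the integral operators above converge in norm as $\eta\to0$. The implicit function theorem for \eqref{eq:Volt} therefore gives the following property.

\medskip\noindent
{\bf(C)} If $\Phi_T^0h^0$ exists, then $\Phi_Th$ exists for $(\eta,h)$ near $(0,h^0)$. As $(\eta,h)\to(0,h^0)$, the solutions of \eqref{eq:Volt} converge in $X$ uniformly on $[0,T]$, and $\Phi_Th\to\Phi^0_Th^0$, $D\Phi_T(h)\to D\Phi^0_T(h^0)$ in norm.

\medskip
By uniqueness, a bounded solution of \eqref{eq:Volt} coincides with the solution of \eqref{NW}.

\subsection{Self-similar solutions}

Put $\overline K=\int_0^\infty e^{-\tau}K(\tau)\,d\tau$, so that $\|\overline K-P\|\le e(\eta)$. Let $\lambda_0$ be the value of $P1$ on $\Sp$. For radial $\varphi$ we have $P\varphi=\varphi|_{\Sp}P1$. Hence
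\[
A^0=\lambda_0^{-p_S/(p_S-1)}P1
\]
is a positive solution of $A^0=P(A^0)^{p_S}$. On radial functions, the linearization of this equation is $\varphi\mapsto\varphi-p_S\lambda_0^{-1}\varphi|_{\Sp}P1$, which is invertible. So for small $\eta$ there is a unique radial $A\in X$ near $A^0$ with $A=\overline KA^p$. We define
\begin{equation}\label{eq:U}
U=\eta^{1/(p-1)}\,t^{-1}(t-|x|)^{-k}A(x/t)\quad\text{for }|x|<t,\qquad U=0\quad\text{otherwise}.
\end{equation}
By \eqref{eq:GK}, $U=GU^p$. Thus $U$ is a self-similar solution, homogeneous of degree $-2/(p-1)$.

For $\ell\in\B$, let $U_\ell$ be the Lorentz transform of $U$ with velocity $\ell$. It is again a self-similar solution. Put $j_\ell(y)=(1-\ell\cdot y)/\sqrt{1-|\ell|^2}$, and let $\tilde y$ be the image of $y$ under the transformation. The profile of $U_\ell$ is
\begin{equation}\label{eq:Al}
A_\ell(y)=j_\ell(y)^{k-1}\Big(\frac{1+|\tilde y|}{1+|y|}\Big)^kA(\tilde y)\in X,
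\qquad A_\ell=A|_{\Sp}\,j_\ell^{k-1}\ \text{ on }\Sp.
\end{equation}

Let $H_\ell$ be the state of $U_\ell$; it is a fixed point of $\Phi_T$. By \eqref{eq:eeta} and \eqref{eq:Al}, both $A_\ell$ and $H_\ell$ converge as $\eta\to0$, locally uniformly in $\ell$, to a positive function $A^0_\ell=P(A_\ell^0)^{p_S}$. On $\Sp$ this function equals $\lambda_0^{-1/(p_S-1)}j_\ell^{p_S-3}$.

The equation $A_\ell=\overline KA_\ell^p$ and the explicit boundary values give
\[
\|A_{\ell+\zeta}-A_\ell\|_X\le C|\zeta|+Ce(\eta)\|A_{\ell+\zeta}-A_\ell\|_X.
\]
So $\ell\mapsto A_\ell$ is locally Lipschitz in $X$, and $H_{\ell+\zeta}-H_\ell=P(A_{\ell+\zeta}^p-A_\ell^p)+O(e(\eta)|\zeta|)$. Therefore
\begin{equation}\label{eq:tangent}
H_{\ell+\zeta}-H_\ell=\zeta\cdot\nabla_\ell A_\ell^0+o(|\zeta|)\quad\text{in }\cH\quad\text{as }(\eta,\zeta)\to0,
\end{equation}
locally uniformly in $\ell$.

\subsection{Solutions that come close to $U_\ell$}

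\begin{lemma}\label{lem:local}
For every $\ell_0\in\B$ there are $\delta_0,\eta_0,c,C>0$ with the following property. Let $\eta\le\eta_0$, and let $u$ be a global solution whose state $h$ at $\theta_1$ satisfies $\|h-A^0_{\ell_0}\|\le\delta_0$. Then $a\le C$ for $\theta\ge\theta_1$. Moreover, either \eqref{D} holds, or there is $\ell\in\B$ with
\[
\|a(\theta)-A_\ell\|_X\le Ce^{-c(\theta-\theta_1)}\qquad(\theta\ge\theta_1).
\]
\end{lemma}

\begin{proof}
Let $\ell$ range over a compact neighbourhood of $\ell_0$. We first study the operator
\[
\mathcal L\psi=-\psi+VP\psi\quad\text{on }C(\Sp),\qquad V=p_S(A_\ell^0)^{p_S-1}.
\]
It is a compact perturbation of $-1$. By the Funk--Hecke formula, $P$ acts on spherical harmonics of degree $j$ as multiplication by
\begin{equation}\label{eq:FH}
\lambda_j=\lambda_0\prod_{i=0}^{j-1}\frac{i+3-p_S}{i+p_S-1}>0.
\end{equation}
Here $\lambda_1/\lambda_0=1/p_S$. So for $\ell=0$, the operator $\mathcal L$ has the simple eigenvalue $\sqrt2$ and the semisimple eigenvalue $0$ of multiplicity three. The rest of its spectrum lies in $[-1,-1/3]$.

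The same holds for every $\ell$, by conjugation. Indeed, the identities
\[
1-\tilde\omega\cdot\tilde\omega'=\frac{1-\omega\cdot\omega'}{j_\ell(\omega)j_\ell(\omega')},\qquad d\tilde\omega=j_\ell^{-2}d\omega
\]
give $P(j_\ell^{1-p_S}\psi(\tilde\omega))=j_\ell^{p_S-3}(P\psi)(\tilde\omega)$ on $\Sp$. The unstable eigenfunction is $(A_\ell^0)^{p_S}$, and the kernel is spanned by the components of $\nabla_\ell(A^0_\ell)^{p_S}$.

For $v\in\cH$, linearization of \eqref{eq:Volt} gives
\[
D\Phi^0_T(A_\ell^0)v=e^{-T}v(T+\cdot)+P\int_0^Te^{(T-\tau)\mathcal L}\,e^{-\tau}Vv(\tau)\,d\tau.
\]
By the spectral decomposition of $\mathcal L$, there are $\alpha\in\R$ and $\zeta\in\R^3$, independent of $T$, such that $|\alpha|+|\zeta|\le C\|v\|$ and
\[
D\Phi^0_T(A_\ell^0)v=\alpha e^{\sqrt2T}A_\ell^0+\zeta\cdot\nabla_\ell A^0_\ell+O(e^{-T/4}\|v\|).
\]

Fix $T$ large, and take $v=h-H_\ell$, $d=\|v\|$. If $d$ and $\eta$ are small, {\bf(C)} gives, for $T'\in\{T,2T\}$,
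\[
\Phi_{T'}h=H_\ell+\alpha e^{\sqrt2T'}A_\ell^0+\zeta\cdot\nabla_\ell A^0_\ell+O(e^{-T/4}d).
\]
The implied constant does not depend on $T$. There are two cases.

Suppose first that $|\alpha|e^{\sqrt2T}>e^{-T/4}d$. Then $|\alpha|e^{2\sqrt2T}\ge e^Td$, and the term containing $\alpha$ dominates $\Phi_{2T}h-H_\ell$ pointwise. Thus, for some $\Lambda>1$, either $\Phi_{2T}h\ge\Lambda H_\ell$ or $\Lambda\Phi_{2T}h\le H_\ell$. The first possibility is excluded by Lemma \ref{lem:order} {\bf(ii)}. The second gives $u\le U_\ell$ from then on, and \eqref{D}.

Otherwise, \eqref{eq:tangent} gives
\[
\|\Phi_Th-H_{\ell+\zeta}\|\le Ce^{-T/4}d\le d/2,\qquad|\zeta|\le Cd,
\]
and we repeat the argument. If the first case never occurs, the distances decrease geometrically. The velocities then stay near $\ell_0$ and converge. The bounds at intermediate times follow from {\bf(C)}.
\end{proof}

\subsection{The limit flow on the sphere}

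In this subsection $p=p_S$. For $b_0\in C(\Sp)$ with $b_0\ge0$, we have $a(\theta)=\Phi^0_\theta(Pb_0)=Pb(\theta)$, where
\begin{equation}\label{eq:flow}
\dot b=-b+(Pb)^p\ \text{ on }\Sp,\qquad b(0)=b_0.
\end{equation}
Let $\overline a$ denote the mean of $a$ over $\Sp$.

We use the following theorem of Chen--Li--Ou \cite{CLO} and Li \cite{Li}. If $0<\lambda<2$, every positive continuous solution of
\[
v(x)=c\int_{\R^2}|x-x'|^{-\lambda}v(x')^{(4-\lambda)/\lambda}\,dx'
\]
has the form $C(\rho^2+|x-x_1|^2)^{-\lambda/2}$. The Harnack inequality in the next proof follows Ye's argument for the Yamabe flow \cite{Ye}, with the integral form of moving spheres from \cite{Li}.

\begin{lemma}\label{lem:flow}
Let $0\le b_0\in C^1(\Sp)$. Suppose that
\[
\int_0^\theta e^{-(\theta-\theta')}\,\overline a(\theta')^p\,d\theta'\le M_0
\]
on the maximal interval of existence of \eqref{eq:flow}. Then $b$ is global. Along a sequence of times, $a(\theta)$ converges in $X$ to $0$ or to some $A_\ell^0$.
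\end{lemma}

\begin{proof}
We may assume $b_0\not\equiv0$. Then $a(0)$ is positive and $C^1$ on $\Sp$. Take the stereographic projection from any pole $\omega_0$. Put $\lambda=2(3-p)$ and $v(x)=\langle x\rangle^{-\lambda}a$. Since $(p+1)\lambda=4$,
\[
\dot v=-v+c\int_{\R^2}|x-x'|^{-\lambda}v(x')^p\,dx'.
\]
For $|x_0|\le1$, let $x^*$ be the inversion of $x$ in the circle $|x-x_0|=\rho$. Put $v^*(x)=(\rho/|x-x_0|)^\lambda v(x^*)$.

We claim that at $\theta=0$ we have $v^*\le v$ outside the circle, for some $\rho>0$ independent of $x_0$ and $\omega_0$. Indeed, $|x-x_0|^{\lambda/2}v$ increases along rays from $x_0$ up to a fixed distance $\rho_1$. This gives the claim for $|x-x_0|\le\rho_1$. For $|x-x_0|\ge\rho_1$, we have $v\ge c|x-x_0|^{-\lambda}$ and $v^*\le C\rho^\lambda|x-x_0|^{-\lambda}$.

Outside the circle,
\[
\pa_\theta(v-v^*)=-(v-v^*)+c\int_{|x'-x_0|\ge\rho}\Big(\frac1{|x-x'|^\lambda}-\frac{\rho^\lambda}{|x-x_0|^\lambda|x^*-x'|^\lambda}\Big)\big(v^p-(v^*)^p\big)\,dx',
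\]
and the kernel is nonnegative. Hence $v^*\le v$ for all $\theta$.

Letting $|x|\to\infty$, we get $a(\omega)\le Ca(\omega_0)$ whenever $\omega\cdot\omega_0\le0$. Any two points of $\Sp$ are orthogonal to a common third point, so $\max a\le C^2\min a$ on $\Sp$. The hypothesis now bounds
\[
b(\theta)=e^{-\theta}b_0+\int_0^\theta e^{-(\theta-\theta')}a(\theta')^p\,d\theta'.
\]
So $b$ is global. Since $P$ is compact on $C(\Sp)$, the orbits of $a$ and $b$ are precompact there.

Along the flow,
\[
\frac d{d\theta}\int_{\Sp}\Big(\frac12bPb-\frac{(Pb)^{p+1}}{p+1}\Big)d\omega=-\int_{\Sp}\dot b\,P\dot b\,d\omega.
\]
By \eqref{eq:FH}, $P$ is positive definite. Hence, along a sequence, $b$ converges uniformly to a solution of $b_\infty=(Pb_\infty)^p$. If $b_\infty\ne0$, the quoted theorem shows that $Pb_\infty$ is a multiple of $j_\ell^{p-3}$ on $\Sp$ for some $\ell\in\B$. The equation fixes the multiple, so $Pb_\infty=A^0_\ell$.
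\end{proof}

\section{The case of radial data with $p$ close to $p_S$}\label{sec:B}

\begin{theorem}\label{thm:B}
There is $p_1>1+\sqrt2$ such that the following holds for $1+\sqrt2<p<p_1$. Let $U$ be the self-similar solution \eqref{eq:U}. For all radial $f,g\in C_c^\infty(\R^3)$ and all $\ep>0$, exactly one of the following occurs:
\begin{itemize}
\item[\bf(i)] $T_\ep<\infty$;
\item[\bf(ii)] \eqref{D} holds;
\item[\bf(iii)] $T_\ep=\infty$ and $u=U\big(1+O((t-|x|)^{-\kappa})\big)$ as $t-|x|\to\infty$, for some $\kappa>0$.
\end{itemize}
\end{theorem}

\begin{remark}
The number $p_1$ does not depend on the data. By Theorem \ref{thm:A} {\bf(ii)}, all three cases occur along every radial family with $I[g]>0$.
\end{remark}

\begin{proof}
Let $u$ be global. By \eqref{eq:M1}, $\limsup_{\theta\to\infty}\|a(\theta)\|_\infty\le M_1$. By Lemma \ref{lem:strip}, $\|a(\theta)\|_X$ is locally bounded. Write $K=P+(K-P)$ in \eqref{eq:a}, and use
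\[
\|P|a|^p\|_X\le C\|a\|_\infty^p,\qquad \||a|^p\|_X\le p\|a\|_\infty^{p-1}\|a\|_X.
\]
Choose $\theta_0$ so that $\|a(\theta)\|_\infty\le2M_1$ for $\theta\ge\theta_0$. As $\theta\to\infty$,
\[
\|a(\theta)\|_X\le CM_1^p+o(1)+Ce(\eta)M_1^{p-1}\sup_{\theta_0\le\theta'\le\theta}\|a(\theta')\|_X.
\]
For small $\eta$ this shows that $\|a\|_X$ is bounded. Letting $\theta_0\to\infty$, we find that its upper limit is at most an absolute constant.

By \eqref{eq:eeta} and radial symmetry, the state $h$ at a late time satisfies
\[
\|h-\vartheta A^0\|\le Ce(\eta)\qquad\text{for some }0\le\vartheta\le C.
\]
Let $\delta_0$ be given by Lemma \ref{lem:local} for $\ell_0=0$, and put $\delta_1=\delta_0/(2\|A^0\|_X)$. Take $\eta$ small. Then, for some $\Lambda>1$:
\begin{itemize}
\item If $\vartheta\ge1+\delta_1$, then $h\ge\Lambda H_0$. This contradicts Lemma \ref{lem:order} {\bf(ii)}.
\item If $\vartheta\le1-\delta_1$, then $\Lambda h\le H_0$, and \eqref{D} holds by Lemma \ref{lem:order} {\bf(i)}.
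\item Otherwise Lemma \ref{lem:local} applies. Either \eqref{D} holds, or $a\to A_\ell$ exponentially in $\theta$. Here $\ell=0$ because $a$ is radial.
\end{itemize}
Exponential decay in $\theta$ is power decay in $s$. Undoing the translation in time changes $U_\ell$ by a factor $1+O(s^{-\beta})$. This proves the theorem.
\end{proof}

\section{The case of general data with $p$ close to $p_S$}\label{sec:C}

We now drop the symmetry assumption. As in \cite{ISW}, no pointwise sign condition is imposed.

\begin{theorem}\label{thm:C}
Let $f,g\in C_c^\infty(\R^3)$ with $I[g]>0$. There is $p_2=p_2(f,g)>1+\sqrt2$ such that, for each $1+\sqrt2<p<p_2$, there is $\ep_*>0$ with the following properties.
\begin{itemize}
\item[\bf(i)] If $\ep<\ep_*$, then \eqref{D} holds.
\item[\bf(ii)] If $\ep=\ep_*$, then $T_\ep=\infty$. There are $\ell\in\B$ and $\kappa>0$ such that $u=U_\ell\big(1+O((t-|x|)^{-\kappa})\big)$ as $t-|x|\to\infty$.
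\item[\bf(iii)] If $\ep>\ep_*$, then $T_\ep<\infty$. For $\ep$ close to $\ep_*$,
\[
c(\ep-\ep_*)^{-1/\mu}\le T_\ep\le C(\ep-\ep_*)^{-1/\mu},
\]
where $c,C>0$ are independent of $\ep$, and $\mu>0$ depends only on $p$.
\end{itemize}
As $p\downarrow1+\sqrt2$, we have $\ep_*\approx\eta^{1/(p(p-1))}$ and $\mu=(\sqrt2+o(1))\eta$.
\end{theorem}

\begin{proof}
{\bf Step 1 (the initial state).} Put $\nu=\ep^p\eta^{-1/(p-1)}$. We have $\cR\ge\ep\overline\cF$ and $\int\overline\cF\,ds>0$. So Proposition \ref{prop:test} {\bf(iv)} gives
\begin{equation}\label{eq:nu}
T_\ep=\infty\quad\Longrightarrow\quad\nu\le C(f,g).
\end{equation}
In particular, only small $\ep$ can give global solutions. By Lemma \ref{lem:decay}, \eqref{D} holds when $\nu\le c(f,g)$.

Fix $S\ge6$. For small $\ep$, the estimate \eqref{eq:gron} shows that the integral equation has a solution with $t|u|\le C\ep$ on the whole strip $1\le s\le S$. It agrees with $u_\ep$ for $t<T_\ep$, and the proof of Lemma \ref{lem:strip} applies to it. Its state at $\eta\log S$ is
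\[
h_\ep(\tau)=\eta^{-1/(p-1)}S^{-\eta}\int_1^SK_{s'/s}\,|\chi tu|^p(s',\cdot)\,ds',\qquad s=Se^{\tau/\eta}.
\]
Let $b_0(\omega)=\int_1^3|\cF(s,\omega)|^{p_S}ds$. This is a nonzero $C^1$ function, and $Pb_0>0$ on $\overline\B$. By Lemmas \ref{lem:K} and \ref{lem:strip}, as $\ep,\eta\to0$,
\begin{align}
h_\ep&=\nu\big(Pb_0+O(S^{-\beta})+o(1)\big)&&\text{in }\cH,\label{eq:h0}\\
\ep\pa_\ep h_\ep&=p\nu\big(Pb_0+O(S^{-\beta})+o(1)\big)&&\text{pointwise, uniformly}.\notag
\end{align}
Hence, for $S$ large and $\ep,\eta$ small, $2h_\ep\le\ep\pa_\ep h_\ep\le3h_\ep$. Therefore
\begin{equation}\label{eq:mono}
(\ep_2/\ep_1)^2h_{\ep_1}\le h_{\ep_2}\le(\ep_2/\ep_1)^3h_{\ep_1}\qquad\text{for small }\ep_1<\ep_2.
\end{equation}

\medskip\noindent
{\bf Step 2 (global solutions).} We claim that there is $M$ such that, for all small $\eta$, every global $u_\ep$ has the following two properties:
\begin{itemize}
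\item $a\le M$ for $s\ge3$;
\item either \eqref{D} holds, or $a$ converges exponentially to some $A_\ell$.
\end{itemize}
Otherwise there are $\eta_n\to0$ and global solutions $u_n$ violating this with $M=n$. By \eqref{eq:nu}, we may assume that $\nu_n\to\nu$. Choose $S_n\to\infty$ slowly. By \eqref{eq:h0}, the states at $\eta_n\log S_n$ converge to $\nu Pb_0$. By Lemma \ref{lem:John}, $a_n\le C$ for $3\le s\le S_n$.

In terms of $a$, Proposition \ref{prop:test} {\bf(iv)} says that $\int^\theta e^{-(\theta-\theta')}\,\overline{a_n}(\theta')^p\,d\theta'\le M_0$. By {\bf(C)}, the solution of \eqref{eq:flow} with initial value $\nu b_0$ satisfies the hypothesis of Lemma \ref{lem:flow}. So it comes arbitrarily close to $0$ or to some $A^0_{\ell_0}$.

Apply {\bf(C)} again. There is a fixed $T$ such that, for large $n$, $a_n$ is uniformly bounded during a slow time $T$, and the state reached at that time has one of two properties. Either it is at most $H_0/2$, or it lies within $\delta_0$ of $A^0_{\ell_0}$. In the first case Lemma \ref{lem:order} applies with $u_2=U$. In the second case Lemma \ref{lem:local} applies. Both contradict the choice of $u_n$.

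\medskip\noindent
{\bf Step 3 (the threshold).} Fix a small $\eta$, and let $\ep_*=\sup\{\ep\;;\;T_\ep=\infty\}$. By Step 1, $\ep_*\approx\eta^{1/(p(p-1))}$.

If $u_{\ep_2}$ is global and $\ep_1<\ep_2$, then $u_{\ep_1}$ satisfies \eqref{D}, by \eqref{eq:mono}, Step 2 and Lemma \ref{lem:order} {\bf(i)}. This proves {\bf(i)}. The bound in Step 2 is uniform in $\ep$, so $u_*=u_{\ep_*}$ is global. By Lemma \ref{lem:decay} {\bf(ii)}, $u_*$ does not satisfy \eqref{D}. Step 2 now gives {\bf(ii)}. Finally, $T_\ep<\infty$ for $\ep>\ep_*$ by the definition of $\ep_*$.

\medskip\noindent
{\bf Step 4 (the unstable mode).} Consider the equation
\[
\Psi=\int_0^\infty e^{-(1+\mu')\tau}K(\tau)\,[pA^{p-1}\Psi]\,d\tau
\]
for radial $\Psi\in X$, normalized by $\Psi=A^0$ on $\Sp$. At $\eta=0$ it has the solution $(\mu',\Psi)=(\sqrt2,A^0)$. The linearization there is $(\dot\mu,\dot\Psi)\mapsto\dot\Psi+\dot\mu A^0/p_S$, with $\dot\Psi=0$ on $\Sp$, and this map is invertible. So there is a nearby solution for small $\eta$.

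Put $\mu=\eta\mu'$, and let $Z$ be the Lorentz transform of $\Omega s^\mu\Psi(x/t)$ with the velocity $\ell$ from {\bf(ii)}. Then
\[
Z\approx\Omega s^\mu,\qquad Z=G(pU_\ell^{p-1}Z).
\]
The positive operator
\[
\mathcal M\varphi=Z^{-1}G(pU_\ell^{p-1}Z\varphi)
\]
satisfies $\mathcal M1=1$. Decrease $\kappa$ so that $\kappa\le\eta$. By Lemma \ref{lem:John},
\begin{equation}\label{eq:Mk}
\mathcal M(s^{-\kappa})\le Cs^{-\kappa},\qquad \mathcal M(1_{s\le S'})\ge c\quad\text{at points with }s\le2S'.
\end{equation}

\medskip\noindent
{\bf Step 5 (the lifespan).} Constants may now depend on everything except $\delta=\ep-\ep_*>0$. On $\{s\ge S,\ t<T_\ep\}$, put
\[
q=(u_\ep-u_*)/Z.
\]
By \eqref{eq:mono} and comparison, $q\ge0$. It satisfies
\[
q=q^{0}+\mathcal M(1_{s>S}Wq),\qquad q^0\approx\delta s^{-\mu-\eta},\qquad
W=\frac{u_\ep^p-u_*^p}{pU_\ell^{p-1}(u_\ep-u_*)}.
\]
By convexity and {\bf(ii)}, $W\ge1-Cs^{-\kappa}$. Moreover, $W\le1+Cs^{-\kappa}+Cqs^\mu$ wherever $qs^\mu\le1$.

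Let $q_j$ be the infimum of $q$ over $S\le s\le2^j$. Fix $j_0$ large. Since $q\ge q^0$, we have $q_{j_0}\ge c\delta$. For $j\ge j_0$ and $2^j<s\le2^{j+1}$, \eqref{eq:Mk} gives
\[
q\ge(1-C2^{-j\kappa})q_{j+1}+c(q_j-q_{j+1}).
\]
Hence $q_j\le(1+C2^{-j\kappa})q_{j+1}$. It follows that $q\ge c\delta$ everywhere, that is, $u_\ep\ge c\delta s^\mu\Omega$.

If $s\ge2S$ and $3s<T_\ep$, then Proposition \ref{prop:test} {\bf(i)} and \eqref{eq:Y} give
\[
Cs^{-k}\ge\int_{2s}^{3s}Y(s,\xi)\,d\xi\ge c(\delta s^\mu)^ps^{-k}.
\]
Therefore $T_\ep\le C\delta^{-1/\mu}$.

For the lower bound, let $\Lambda$ be large and $\delta$ small. Suppose that $q\le\Lambda\delta$ for $t\le T$, where $T<T_\ep$ and $T\le(\Lambda^2\delta)^{-1/\mu}$. Then $qs^\mu\le1/\Lambda$ there. Let $Q_j$ be the supremum of $q$ over $\{S\le s\le2^j,\ t\le T\}$. By \eqref{eq:gron}, $Q_{j_0}\le C\delta$. For $j\ge j_0$ with $2^j\le T$, the same argument as above gives
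\[
Q_{j+1}-Q_j\le C\big(2^{-j\kappa}+\Lambda\delta2^{j\mu}\big)Q_{j+1}+C\delta2^{-j\kappa}.
\]
The sum of $\Lambda\delta2^{j\mu}$ over these $j$ is at most $C/\Lambda$. So $q\le C\delta$ for $t\le T$, with $C$ independent of $\Lambda$.

Take $\Lambda>2C$. By continuity in $T$, the bound $q\le\Lambda\delta$ persists up to time $\min\{T_\ep,(\Lambda^2\delta)^{-1/\mu}\}$. The solution is bounded up to that time, so $T_\ep\ge(\Lambda^2\delta)^{-1/\mu}$. This completes the proof of {\bf(iii)}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BS} M. Beceanu, A. Soffer, A positivity criterion for the wave equation and global existence of large solutions, preprint (2016).
\bibitem{BCT} P. Bizo\'n, T. Chmaj, Z. Tabor, On blowup for semilinear wave equations with a focusing nonlinearity, Nonlinearity {\bf17} (2004), 2187--2201.
\bibitem{BZ} P. Bizo\'n, A. Zengino\u{g}lu, Universality of global dynamics for the cubic wave equation, Nonlinearity {\bf22} (2009), 2473--2485.
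\bibitem{CLO} W. Chen, C. Li, B. Ou, Classification of solutions for an integral equation, Comm. Pure Appl. Math. {\bf59} (2006), 330--343.
\bibitem{DZ} R. Donninger, A. Zengino\u{g}lu, Nondispersive decay for the cubic wave equation, Anal. PDE {\bf7} (2014), 461--495.
\bibitem{DKM} T. Duyckaerts, C. Kenig, F. Merle, Classification of radial solutions of the focusing, energy-critical wave equation, Camb. J. Math. {\bf1} (2013), 75--144.
\bibitem{DN} T. Duyckaerts, G. Negro, Global solutions with asymptotic self-similar behaviour for the cubic wave equation, arXiv:2304.09567.
\bibitem{GLS} V. Georgiev, H. Lindblad, C. D. Sogge, Weighted Strichartz estimates and global existence for semilinear wave equations, Amer. J. Math. {\bf119} (1997), 1291--1319.
\bibitem{HW} A. Haraux, F. B. Weissler, Non-uniqueness for a semilinear initial value problem, Indiana Univ. Math. J. {\bf31} (1982), 167--189.
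\bibitem{ISW} M. Ikeda, M. Sobajima, K. Wakasa, Test function method for blow-up phenomena of semilinear wave equations and their weakly coupled systems, arXiv preprint (2018).
\bibitem{John} F. John, Blow-up of solutions of nonlinear wave equations in three space dimensions, Manuscripta Math. {\bf28} (1979), 235--268.
\bibitem{Kavian} O. Kavian, Remarks on the large time behaviour of a nonlinear diffusion equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf4} (1987), 423--452.
\bibitem{KW} O. Kavian, F. B. Weissler, Finite energy self-similar solutions of a nonlinear wave equation, Comm. Partial Differential Equations {\bf15} (1990), 1381--1420.
\bibitem{Kawanago} T. Kawanago, Asymptotic behavior of solutions of a semilinear heat equation with subcritical nonlinearity, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf13} (1996), 1--15.
\bibitem{Li} Y. Y. Li, Remark on some conformally invariant integral equations: the method of moving spheres, J. Eur. Math. Soc. {\bf6} (2004), 153--180.
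\bibitem{Lindblad} H. Lindblad, Blow-up for solutions of $\Box u=|u|^p$ with small initial data, Comm. Partial Differential Equations {\bf15} (1990), 757--821.
\bibitem{MZ} F. Merle, H. Zaag, Determination of the blow-up rate for the semilinear wave equation, Amer. J. Math. {\bf125} (2003), 1147--1164.
\bibitem{Pecher} H. Pecher, Self-similar and asymptotically self-similar solutions of nonlinear wave equations, Math. Ann. {\bf316} (2000), 259--281.
\bibitem{Strauss} W. A. Strauss, Nonlinear scattering theory at low energy, J. Funct. Anal. {\bf41} (1981), 110--133.
\bibitem{Ye} R. Ye, Global existence and convergence of Yamabe flow, J. Differential Geom. {\bf39} (1994), 35--50.
\bibitem{YZ} B. Yordanov, Q. S. Zhang, Finite time blow up for critical wave equations in high dimensions, J. Funct. Anal. {\bf231} (2006), 361--374.
\bibitem{Zhou92} Y. Zhou, Blow up of classical solutions to $\Box u=|u|^{1+\alpha}$ in three space dimensions, J. Partial Differential Equations {\bf5} (1992), 21--32.
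\bibitem{Zhou07} Y. Zhou, Blow up of solutions to semilinear wave equations with critical exponent in high dimensions, Chin. Ann. Math. Ser. B {\bf28} (2007), 205--212.
\end{thebibliography}

\end{document}
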